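\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
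\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\TS}{TS}

\begin{document}

\title{Ext-branching laws modulo $p$ and Galois cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 11F70, 14G45}

\begin{abstract}
For a family of mod $p$ representations of $\GL_n(F)$ and its inner forms, built from the Fargues--Fontaine curve, we prove that Ext-branching to maximal tori is given by exterior powers of Galois cohomology. For $n=2$ we prove that these representations occur in spaces of automorphic forms. This describes explicitly the supersingular constituents in the mod $p$ Langlands correspondence for unramified $F$ and generic reducible Galois representations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be an extension of $\Q_p$ of degree $d$. Prasad \cite{Pr} proposed to study the restriction of a representation of a $p$-adic group to a subgroup $H$ through all the groups $\Ext^i_H$, and suggested that these groups come from geometry. For complex representations the answers are of multiplicity one type, cf.\ \cite{CS}. This paper is about coefficients of characteristic $p$, where the Ext groups turn out to be made of Galois cohomology.

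The first case is restriction from $\GL_2(F)$ to a maximal torus. After work of Morra \cite{Mo}, Chen and Wang \cite{CW} treated the principal and special series of $\GL_2(F)$ and the supersingular representations of $\GL_2(\Q_p)$, and found multiplicities $1$ and $2$. Zhao \cite{Zh} has a finiteness theorem for a ramified torus. When $F\ne\Q_p$, the supersingular representations of arithmetic interest are defined as subquotients of spaces of automorphic forms, and to describe them locally is a central problem of the mod $p$ Langlands program, cf.\ \cite{BHHMS}, \cite{B+}. For reducible Galois representations we give both a description and the branching law, and the branching law is used to prove the description.

Let $\cE_m$ be the semistable bundle of rank $n$ and degree $m\ge0$ on the Fargues--Fontaine curve. Its automorphism group $G_m$ is an inner form of $\GL_n(F)$, split if $n\mid m$. Let $Y_m$ be the space of nonzero sections of $\cE_m$ modulo $F^\times$. A mod $p$ character $\chi$ of $F^\times$ gives a local system $L_\chi$ on $Y_m$. Put
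$$\Pi_m=\Pi_m(\chi)=H^m(Y_m,L_\chi).$$
For example $Y_0=\PP^{n-1}(F)$, and $\Pi_0$ is a degenerate principal series. Let $\omega$ be the mod $p$ cyclotomic character. The main results are as follows.

Theorem \ref{branch} proves, for all $F$, $n$, $p$ and $\chi\ne1,\omega^n$, that $\Pi_m$ is admissible, and computes its Ext-branching to every maximal torus. For a field $E$ of degree $n$ over $F$ and a character $\theta$ of $E^\times$ extending $\chi$, the higher Ext groups vanish and
$$\Hom_{E^\times}(\theta,\Pi_m)\cong\textstyle\bigwedge^mH^1(E,\theta).$$

Theorems \ref{local} and \ref{global} are for $n=2$, any $F$, and $p>2d+1$. They prove that a mod $p$ Hecke eigenspace containing a generic principal series $\Pi_0$ contains a successive extension of
$$\Pi_0,\ \Pi_2,\ \Pi_4,\ \dots,\ \Pi_{2d}.$$
The representations $\Pi_2,\dots,\Pi_{2d-2}$ have supersingular socle (Proposition \ref{ss}). For unramified $F$, in the multiplicity one setting of Breuil, Herzig, Hu, Morra and Schraen, the $\Pi_{2j}$ are \emph{exactly} the Jordan--H\"older constituents of the eigenspace (Corollary \ref{exact}). The toric multiplicities of the eigenspace are then $2^{2d-1}$ for a nonsplit torus and $\binom{2d}{d}$ for the split one. On the way we compute Scholze's Jacquet--Langlands functor on all the $\Pi_{2j}$. We do not treat Galois representations which are irreducible at $p$, and for general $F$ we do not prove that the $\Pi_{2j}$ are irreducible.

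The $\Pi_m$ are stalks of geometric Eisenstein series in the sense of Drinfeld, Laumon and Braverman--Gaitsgory \cite{BG}, which Hamann \cite{Ha} studied on the Fargues--Fontaine curve with coefficients prime to $p$. The toric computation imitates Hecke's formula for periods of Eisenstein series. The space $Y_1$ is closely related to the quotient of the Lubin--Tate tower in \cite{JL}. Grassmannians of Banach--Colmez spaces are the subject of the recent preprint \cite{Yi}. We have not compared our results with it, and we claim no novelty for the spaces $Y_m$ or for the idea of taking their mod $p$ cohomology.

\section{Preliminaries}

Representations are smooth, over a finite field $k$ of characteristic $p$ which is enlarged when the values of a character require it. For a $p$-adic field $E$ let $\Gamma_E$ and $W_E$ be its Galois and Weil groups. We identify their characters with those of $E^\times$ so that the mod $p$ cyclotomic character $\omega_E$ is $x\mapsto N_{E/\Q_p}(x)|N_{E/\Q_p}(x)|$. Put $W=W_F$, $\omega=\omega_F$, $U=\cO_F^\times$.

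Diamonds are over $\Fb$, and $C$ is the tilt of $\mathbb C_p$. A geometric point is a space $S=\Spa(C',C'^+)$ with $C'$ algebraically closed. We use the following facts from \cite[\S\S14, 16]{S2}, which hold for $p$-torsion coefficients.
\begin{enumerate}
\item[(a)] \'Etale cohomology satisfies v-descent, and takes cofiltered limits of spatial diamonds to colimits.
\item[(b)] If $f$ is qcqs, $Rf_*$ commutes with quasi-pro-\'etale base change, so its stalks are the cohomology of the fibres over geometric points. If $f$ is proper and quasi-pro-\'etale, $f_*$ is exact.
\end{enumerate}
Cohomology of an equivariant sheaf is regarded as a complex of smooth representations, cf.\ \cite{HM}.

Over $\mathbb C_p$, a section of a line bundle on $X$ with zero locus $Z$ has a Kummer class in $H^2_Z(X,k(1))$. Cup product with it gives the \emph{Gysin map} $\RG(Z,\cF)\to\RG(X,\cF)(1)[2]$. This is functorial in $\cF$ and compatible with pull-back and group actions. Its composite with restriction to $Z$, in either order, is cup product with the first Chern class. No purity theorem is involved.

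For $X$ partially proper over a perfectoid field put $\RG_c(X,\cF)=\varinjlim\RG(\overline V,j_{V!}\cF)$, where $V$ runs over the quasi-compact open subsets. If $u:X'\to X$ is \'etale or a torsor under a $p$-adic Lie group, with $X'$ partially proper, then the closures $\overline V\subset X'$ are proper and quasi-pro-\'etale over $X$. Hence $\RG_c(X',\cF)=\RG_c(X,u_!\cF)$.

For a $p$-adic Lie group $H$ let $V\mapsto V_{hH}$ denote derived coinvariants \cite{He}, so that $\RHom_H(V,k)=(V_{hH})^*$. Let $D$ be the quaternion division algebra over $F$.

\begin{lemma}\label{torsor}
Let $u:X'\to X$ be an $H$-torsor of partially proper diamonds.
\begin{enumerate}
\item If $H$ is a compact group times $\Z^r$, then $\RG(H,\RG_c(X',u^*\cF))=\RG_c(X,\cF)[-r]$.
\item If $H$ is $F$, $D^\times$ or $\GL_2(F)$ and has no $p$-torsion, then $\RG_c(X',u^*\cF)_{hH}=\RG_c(X,\cF)[\dim H]$.
\end{enumerate}
\end{lemma}

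\begin{proof}
The sheaf $u_!u^*\cF$ is $\cF$ tensored with the sheaf associated to $C_c^\infty(H)$. In (1), $\RG(H,C_c^\infty(H))=k[-r]$. In (2), Lazard's Poincar\'e duality gives $V_{hH_0}=\RG(H_0,V)[\dim H]$ for compact open $H_0$, the dualizing character being trivial. Hence $C_c^\infty(H)_{hH}=k[\dim H]$. Moreover $V_{hH}$ is obtained from the $V_{hH_0}$ by a filtered colimit (for $F$) or by finitely many cones (using the extended building). So it commutes with $\RG_c(X,-)$.
\end{proof}

For a vector bundle $\cE$ on the Fargues--Fontaine curve of $F$ let $\BC(\cE)$ be its space of sections. Put $Y(\cE)=(\BC(\cE)\setminus0)/F^\times$; over a geometric point this is a proper spatial diamond \cite[II.2.16]{FS}. The sections of $L_\chi$ are the locally constant functions $f$ on $\BC(\cE)\setminus0$ with $f(zs)=\chi(z)^{-1}f(s)$. The bundles $\cE_m$ come from isocrystals, so $Y_m=Y(\cE_m)$ is defined over $\Fb$.

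For the line bundle $\cO(m)$ on the curve of a field $E$ we get the space $\Div^m_E$ of divisors of degree $m$, with local systems $L_\theta$. The sum map $\Sigma:(\Div^1_E)^m\to\Div^m_E$ is quasi-pro-\'etale and is the quotient by $S_m$ \cite[II.3.6]{FS}. Multiplication of sections gives an $S_m$-equivariant isomorphism $\Sigma^*L_\theta=L_\theta^{\boxtimes m}$. Finally $\Div^1_E=[\Spa C/W_E]$, and by Lubin--Tate theory $L_\theta$ on $\Div^1_E$ is the local system of the Galois character $\theta$ \cite{Fa}.

\section{A symmetric K\"unneth theorem}

The following is an analogue of Deligne's symmetric K\"unneth formula \cite[XVII, 5.5]{De}. For the comparison of powers of $\Div^1_E$ with Galois groups see also \cite{We}, \cite{CKZ}.

\begin{thm}\label{kunneth}
Let $\theta\ne1,\omega_E$ be a character of $E^\times$. For every geometric point $S$,
$$\RG(\Div^m_E\times S,L_\theta)\cong\textstyle\bigwedge^mH^1(E,\theta)[-m],$$
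compatibly with change of $S$.
\end{thm}

In this section we work over $S=\Spa(C',C'^+)$. Let $\F_q$ be the residue field of $E$. The space $Z=(\Spa C\times_{\F_q}S)/\varphi_C^\Z$ is a $\Gamma_E$-torsor over $\Div^1_E$. Call a space acyclic if $\RG(-,k)=k$.

\begin{lemma}\label{acyclic}
All powers of $Z$ over $S$ are acyclic.
\end{lemma}

\begin{proof}
By (b) and induction it suffices to treat $Z$ itself, for all $S$. It is the base change, along a map $\F_q((u))\to C'$, of the Fargues--Fontaine curve attached to $C$ and $\F_q((u))$. That curve has $\RG(\cO)=\F_q((u))$ \cite[II.2.5]{FS}. This is computed by a finite \v Cech complex of Banach spaces, and completed tensor product over $\F_q((u))$ is exact. So $\RG(Z,\cO)=C'$, and the Artin--Schreier sequence finishes the proof.
\end{proof}

\begin{lemma}\label{quot}
Let $\mathcal A$ be the direct image of $k$ under $Z^m\to\Div^m_E$. For every subgroup $H\subset S_m$ we have $\RG(\Div^m_E,\mathcal A^H)=k$.
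\end{lemma}

\begin{proof}
Stratify $Z^m$ by the number $r$ of distinct coordinates. The resulting filtration of $\mathcal A$ stays exact on taking $H$-invariants, because the stalks are spaces of functions on profinite sets and invariants are functions on the quotient sets. The piece $r=1$ has cohomology $k$.

For $r\ge2$ the piece of $\mathcal A^H$ is a sum of sheaves $\mathcal C^{H'}$. Here $\mathcal C$ is the direct image from a partial diagonal $Z^r$ of $j_!k$, where $j$ is the inclusion of the configuration space, and $H'\subset S_r$. As $H'$ acts freely on the configuration space, the stalks of $\mathcal C$ are $H'$-acyclic. Thus $\RG(\mathcal C^{H'})=\RG(H',\RG(Z^r,j_!k))$. All intersections of diagonals in $Z^r$ are acyclic by Lemma \ref{acyclic}, hence so is their union. Therefore $\RG(Z^r,j_!k)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kunneth}]
Write $\TS^mV=(V^{\otimes m})^{S_m}$. For a smooth $k[\Gamma_E]$-module $M$ put $M^{(m)}=(\Sigma_*M^{\boxtimes m})^{S_m}$. Its stalk at a divisor $\sum m_ix_i$ is $\bigotimes\TS^{m_i}M$, and $\theta^{(m)}=L_\theta$.

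Let $M^r=C^\infty(\Gamma_E^{r+1},\theta)$ be the standard cosimplicial resolution of $\theta$. The map $\theta\to M^\bullet$ is a homotopy equivalence of cosimplicial vector spaces, and every functor preserves these. Looking at stalks, $L_\theta\to(M^\bullet)^{(m)}$ is a resolution.

If $M=C^\infty(\Gamma_E,V)$, then $M^{(m)}=(\mathcal A\otimes V^{\otimes m})^{S_m}$. Since $V^{\otimes m}$ is a permutation module, Lemma \ref{quot} shows that the natural map $\TS^m(M^{\Gamma_E})\to\RG(M^{(m)})$ is an isomorphism. So $\RG(L_\theta)$ is $\TS^m$ of the cosimplicial space of cochains of $\Gamma_E$ with values in $\theta$. By Tate duality the latter has cohomology only in degree $1$. The theorem now follows by dualizing the formula $L\mathrm{Sym}^m(V[1])=(\bigwedge^mV)[m]$ \cite[I.4.3.2.1]{Il}.
\end{proof}

By (b), the independence of $S$ also gives the K\"unneth formula for products of the $\Div^m_E$ over $S$. If $p>m$ then $L_\theta$ is a summand of $\Sigma_*\Sigma^*L_\theta$, so $\Sigma^*$ is injective on cohomology.

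\section{Branching laws from inner forms of $\GL_n(F)$ to maximal tori}

A maximal torus of $G_m$ is $E^\times$ for an \'etale algebra $E=E_1\times\dots\times E_r$ of degree $n$. The action of $E$ makes $\cE_m$ the sum of the direct images of line bundles $\cO(m_i)$ on the curves of the fields $E_i$, where $m_i=m[E_i:F]/n$. We take Ext groups with the central character fixed, so that $\Ext^a_{E^\times}(\theta,\pi)=H^a(E^\times/F^\times,\pi\otimes\theta^{-1})$.

\begin{thm}\label{branch}
Let $\chi\ne1,\omega^n$.
\begin{enumerate}
\item $H^i(Y_m\times S,L_\chi)$ vanishes for $i\ne m$. For $i=m$ it is an admissible representation $\Pi_m$ of $G_m$ with central character $\chi$, canonically independent of the geometric point $S$. It is nonzero if and only if $m\le nd$.
\item Let $\theta=(\theta_i)$ be a character of $E^\times$ extending $\chi$, with $\theta_i\ne1,\omega_{E_i}$ for all $i$ (this is automatic if $r=1$). Then
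$$\Ext^a_{E^\times}(\theta,\Pi_m)\cong\begin{cases}\bigotimes_{i=1}^r\bigwedge^{m_i}H^1(E_i,\theta_i)&\text{if }a=r-1,\\0&\text{otherwise.}\end{cases}$$
\end{enumerate}
\end{thm}

\begin{proof}
Put $T=E^\times/F^\times$, and first let $E$ be a field. Then $T$ is compact and $Y_m\to\Div^m_E$ is a $T$-torsor. The direct image of $L_\chi$ is the union, over the open subgroups of $\cO_E^\times$, of its invariants. Over $\Fb$ each of these is a finite successive extension of sheaves $L_\theta$ with $\theta|_{F^\times}=\chi$, hence $\theta\ne1,\omega_E$.

Theorem \ref{kunneth} therefore shows that the cohomology is in degree $m$ and is unchanged by pull-back along any $S'\to S$. It also shows that open subgroups of $\cO_E^\times$ have finite dimensional invariants, so $\Pi_m$ is admissible. Descent gives
$$\RG(T,\Pi_m\otimes\theta^{-1})[-m]=\RG(\Div^m_E\times S,L_\theta).$$
This is (2) for $r=1$. As $\dim H^1(E,\theta)=nd$, it also decides when $\Pi_m\ne0$.

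To see that the independence of $S$ is canonical, use the two projections of $\Spa C\times\Spa C$. By (b) they give two trivializations of the relative cohomology, which agree on the diagonal. They agree everywhere because $\Spa C\times\Spa C$, a limit of punctured discs, is connected. In particular $W$ acts trivially on $\Pi_m$.

For general $E$, stratify $Y_m$ by the set of components of the section $(s_1,\dots,s_r)$ which vanish. On a stratum with $s_i=0$ the group $E_i^\times$ acts trivially. As $\theta_i\ne1$ and $T$ is abelian, such a stratum contributes nothing. The open stratum is a $T$-torsor over $\prod\Div^{m_i}_{E_i}$, and $T$ is a compact group times $\Z^{r-1}$. Lemma \ref{torsor}(1) and Theorem \ref{kunneth} give (2).
\end{proof}

When $E$ is a field, (2) says that $\Pi_m\otimes\theta^{-1}$ is an injective $T$-module. For $n\ge2$ it then has no coinvariants under an open pro-$p$ subgroup of $T$. Hence
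\begin{equation}\label{noquot}
\Pi_m\text{ has no nonzero finite dimensional quotient.}
\end{equation}

\section{Scholze's functor, and supersingularity}

From now on $n=2$ and $G=\GL_2(F)$, with upper triangular subgroup $B$ and unipotent radical $N$. We assume
\begin{equation}\label{gen}
p>2d+1,\qquad \chi|_U\notin\{1,\omega|_U,\omega^2|_U\},
\end{equation}
so that $G$ and $D^\times$ have no $p$-torsion. Put $\lambda=\chi\omega^{-1}$ and $\Pi_{-1}=0$. Twisting by $\cO(1)$ identifies $G_m$ with $G$ for even $m$ and with $D^\times$ for odd $m$. We have $\Pi_0=\Ind_B^G(\chi\otimes1)$. Spaces $Y(\cE)$ are now taken over $\Spa C$. The divisor $\infty:\Spa C\to\Div^1_F$ is $W$-invariant, so $W$ acts on all the constructions below.

Let $m$ be even, and let $\cM$ be the space of injections $\cE_m\to\cE_{m+1}$ with cokernel supported at $\infty$. It does not depend on $m$, and is the Lubin--Tate space at infinite level \cite{SW}. For a line $\ell\subset\cE_{m+1}|_\infty$ let $\cE_\ell$ be the sheaf of sections whose value lies in $\ell$. Then $\cM=\mathrm{Isom}(\cE_m,\cE_\ell)$ is a $G$-torsor over the $\PP^1$ of such lines. A representation $\pi$ of $G$ gives a sheaf $\cF_\pi$ on $\PP^1$, and Scholze's functor is
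$$\cS\pi=\RG(\PP^1,\cF_\pi),\qquad\cS^i\pi=H^i(\PP^1,\cF_\pi),$$
with its action of $D^\times\times W$. By \cite[Theorem 1.1, Proposition 4.7]{S1} it preserves admissibility, and $\cS^0\pi=\cS^0(\pi^{\SL_2(F)})$. Taking determinants shows that $\cS^0(\eta\circ\det)$ is a line on which $W$ acts by $\eta$ and the centre by $\eta^2$.

\begin{lemma}\label{blowup}
For $m\ge1$ let $\widetilde Y_m$ be the space of pairs $(\ell,s)$ with $s\in Y_m$ and $\ell\subset\cE_m|_\infty$ a line containing $s(\infty)$. Then, equivariantly for $G_m\times W$,
$$\RG(\widetilde Y_m,L_\chi)=\big(\Pi_m\oplus(\Pi_{m-2}\otimes\lambda)\big)[-m].$$
The second projection is restriction to $\PP^1\times Y(\cE_m(-\infty))$ followed by integration over $\PP^1$.
\end{lemma}

\begin{proof}
The map $g:\widetilde Y_m\to Y_m$ is an isomorphism outside $Y'=Y(\cE_m(-\infty))$ and has fibre $\PP^1$ over $Y'$. So there is a triangle $L_\chi\to Rg_*L_\chi\to L_\chi|_{Y'}(-1)[-2]$. The subspace $\PP^1\times Y'$ is the zero locus of $s(\infty)$, a section of a line bundle of degree $-1$ along $\PP^1$. Its Gysin map splits the triangle. Finally, a section of $\cO(1)$ with divisor $\infty$ identifies $\cE_{m-2}$ with $\cE_m(-\infty)$. These sections form the $F^\times$-torsor defining $L_\chi$ on $\Div^1_F$, so $\RG(Y',L_\chi)=\Pi_{m-2}\otimes\chi\,[2-m]$.
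\end{proof}

\begin{prop}\label{scholze}
For even $m$ we have $\cS^0\Pi_m=\cS^2\Pi_m=0$ and
$$\cS^1\Pi_m=\Pi_{m+1}\oplus(\Pi_{m-1}\otimes\lambda).$$
\end{prop}

\begin{proof}
The map $\widetilde Y_{m+1}\to\PP^1$ has fibres $Y(\cE_\ell)$, and its pull-back to $\cM$ is $Y_m\times\cM$. By (b) and Theorem \ref{branch}(1), the direct image of $L_\chi$ is $\cF_{\Pi_m}[-m]$. Apply Lemma \ref{blowup}.
\end{proof}

The branching law gives the following criterion for injectivity.

\begin{lemma}\label{inj}
Let $2\le m\le2d$ be even. Let $\pi$ be admissible with $\cS^0\pi=0$, and suppose that all irreducible $W$-subquotients of $\cS^1\pi$ are $1$ or $\lambda$. If $\phi:\Pi_m\to\pi$ is such that $\cS^1\phi$ is injective on $\Pi_{m-1}\otimes\lambda$, then $\phi$ is injective.
\end{lemma}

\begin{proof}
Choose a quadratic field $E/F$, with conjugation denoted by a bar. Realize $\cE_m$ and $\cE_{m+1}$ as line bundles on the curve of $E$. Let $y:\Spa C\to\Div^1_E$ be the tautological divisor. Then $\cE_{m+1}(-y)=\cE_x$ for a point $x\in\PP^1$ fixed by $W_E$, and $\cE_{m+1}(-\infty)=\cE_x(-\bar y)$.

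The fibre of $\cM$ at $x$ is induced from the $E^\times$-torsor of sections of $\cO(1)$ with divisor $y$. So an eigenvector $v$ of $E^\times$ with character $\theta$, in any representation $\sigma$ of $G$, gives a $W_E$-map $\theta\to\cF_\sigma|_x$. The Gysin map of $x$ turns this into a class
$$c(v)\in H^2(W_E,\cS\sigma\otimes\omega_E\theta^{-1}),$$
functorial in $\sigma$.

Let $\sigma=\Pi_m$ and $v\ne0$. We claim that the component of $c(v)$ in $H^1(W_E,\Pi_{m-1}\otimes\bar\theta)$ is nonzero; note that $\lambda|_{W_E}\omega_E\theta^{-1}=\bar\theta$. Restriction from $Y(\cE_\ell)$ to $Y(\cE_{m+1}(-\infty))$ is a map from $\cF_{\Pi_m}$ to a constant complex on $\PP^1$. For a constant complex, the Gysin map followed by integration is the identity. So by Lemma \ref{blowup} our component is the $W_E$-equivariant restriction of $v$ along $Y(\cE_x(-\bar y))\subset Y(\cE_x)$. Modulo $E^\times$ and $W_E$ this inclusion is
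$$a:\Div^{m-1}_E\times\Div^1_E\to\Div^m_E\times\Div^1_E,\qquad(\Delta,y)\mapsto(\Delta+\bar y,y).$$
By Theorem \ref{branch}, $v$ is a class of degree $m$ on the target with coefficients $L_\theta\boxtimes k$. After base change to a geometric point it is the pull-back of a nonzero class on $\Div^m_E$. Since $\Sigma^*$ is injective, $a^*v\ne0$. This class lies in $H^1(W_E,\bar\theta)\otimes\Hom_{E^\times}(\theta,\Pi_{m-1})$, which embeds in $H^1(W_E,\Pi_{m-1}\otimes\bar\theta)$. The claim follows.

As $\lambda\ne1$, the kernel of $\cS^1\phi$ lies in the summand $\Pi_{m+1}$. If $V$ is its image, $c(v)$ therefore has nonzero image in $H^1(W_E,V\otimes\omega_E\theta^{-1})$. This group embeds in $H^1(W_E,\cS^1\pi\otimes\omega_E\theta^{-1})$, because the characters $\omega_E\theta^{-1}$ and $\bar\theta$ are nontrivial. The latter embeds in $H^2(W_E,\cS\pi\otimes\omega_E\theta^{-1})$, because $\cS^0\pi=0$. So $c(\phi v)\ne0$. Thus $\ker\phi$ contains no eigenvector of $E^\times$, and is zero.
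\end{proof}

\begin{prop}\label{ss}
For $0<j<d$, every irreducible subrepresentation of $\Pi_{2j}\otimes_k\Fb$ is supersingular.
\end{prop}

\begin{proof}
Write a section of $\cO(j)^2$ as $(s_1,s_2)$. The closed subset $s_2=0$ of $Y_{2j}$ is $\Div^j_F$ with trivial action of $N$. Since $k_{hN}=k$, it contributes to $\RG(Y_{2j},L_\chi)_{hN}$ only in degree $j$.

On the complement $V$ the group $N$ acts freely. The fibre of $V/N\to\Div^j_F$ at $\Delta$ is the space of sections of $\cO(j)|_\Delta$. After pull-back to $(\Div^1_F)^j$ this is a tower of $j$ bundles of affine lines, and $\RG_c(\mathbb A^1,k)=k(-1)[-2]$. So $\RG_c(V/N,L_\chi)$ is a summand of $\RG(\Gamma_F,\lambda)^{\otimes j}[-2j]$. By Lemma \ref{torsor}(2), $V$ contributes only in degree $3j-d$.

The group $H_d(N,\Pi_{2j})$ sits in degree $2j-d$, so it vanishes. The functor $H_d(N,-)$ is left exact, and is nonzero on $C_c^\infty(N)$. As $C_c^\infty(N)$ is contained in every principal series and every twist of the Steinberg representation, these do not embed in $\Pi_{2j}$. Characters do not embed since $\cS^0\Pi_{2j}=0$. By \cite{BL} the remaining irreducible admissible representations are supersingular.
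\end{proof}

\section{A vanishing theorem}

The next proposition controls the boundary of Drinfeld's upper half plane. Let $1\le e\le d$ and $m=2e$. Let $P\subset Y_m$ be the locus where $s_1\ne0$, $s_2\ne0$ and $s_2(\infty)=0$.

\begin{prop}\label{vanish}
Let $\nu$ be a character of $W$ with $\chi\nu\ne\omega^2$ on $U$. Then $\RG(W,\RG_c(P,L_\chi)\otimes\nu)$ has no cohomology in degrees $>m$.
\end{prop}

Put $\B=\BC(\cO(1))\setminus0$. By \cite[II.2.2]{FS}, $\B=\Spa K$, where $K=\Fb((u^{1/p^\infty}))$ is the tilt of the completion of $F^{\rm ab}$. The action of $U$ is defined over the residue field $\F_q$ of $F$, and a uniformizer $\varpi$ acts by $u\mapsto u^{q^{\pm1}}$. Put $R=K/\m_K$, a module of the kind used in Colmez's Kirillov model. In this section tensor products with $R$ are over $\Fb$.

\begin{lemma}\label{sen}
Let $M$ be a smooth $\Fb[U]$-module. Then $H^i(U,R\otimes M)=0$ for $i\ge2$, and also for $i=1$ unless $\omega^{-1}$ is a quotient of $M$.
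\end{lemma}

\begin{proof}
The inertia group $I\subset W$ acts on $K$ through $U$. By the definition of $L_\theta$, the character $\omega^{-1}$ of $U$ pulls back to the cyclotomic character of $I$. Let $M'$ be the largest quotient of $M$ on which $I$ acts by this character. We show that $H^{\ge2}$ vanishes and that $M\to M'$ is an isomorphism on $H^1$. For this we may assume $\dim M<\infty$.

In a finite extension of perfect valued subfields of $C$ the trace is surjective on maximal ideals. Hence $(C/\m_C)\otimes M$ is acyclic for the Galois group of any perfectoid subextension. Applied to $K$, this gives $H^i(U,R\otimes M)=H^i(I,(C/\m_C)\otimes M)$.

Now apply it to the kernel $I_0\subset I$ of the $p$-adic cyclotomic character. As $I/I_0$ is open in $\Z_p^\times$, we get $H^{\ge2}=0$, and $H^1$ is the space of $I/I_0$-coinvariants of
$$(\overline L\otimes M)^{I_0}/(\m_{\overline L}\otimes M)^{I_0}.$$
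Here $L$ is the field of norms, a finite separable extension of $\Fb((\varepsilon-1))$. Both numerator and denominator are exact in $M$. The numerator is the union of the spaces $(L_r\otimes M)^{I_0}$, where $L_r=(L^{\rm sep})^{1/p^r}$.

By residue duality, an invariant continuous linear form on $(L_r\otimes M)^{I_0}$ is an element of $(M^*\otimes L_r\,d\log\varepsilon^{1/p^r})^I$. The invariants in $L_r$ of an open subgroup of $I$ are $\Fb$, and $I$ acts on $d\log\varepsilon^{1/p^r}$ by the cyclotomic character. So every such form comes from $M'$, as required.
\end{proof}

\begin{lemma}\label{cech}
Let $\varphi$ be the absolute Frobenius. Then, equivariantly for $(F^\times)^m$,
$$\RG_c(\B^m,\F_p)=\RG(\varphi^\Z,R^{\otimes m})[1-m].$$
\end{lemma}

\begin{proof}
Let $X$ be the analytic locus of $\Spa\Fb[[u_1^{1/p^\infty},\dots,u_m^{1/p^\infty}]]$, a qcqs perfectoid space. Then $j:\B^m\to X$ is the locus $u_1\cdots u_m\ne0$, and the left side is $\RG(X,j_!\F_p)$. If $\mathcal I$ is the ideal of the complement, $j_!\F_p$ is resolved by $\varphi-1:\mathcal I\to\mathcal I$.

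Cover $X$ by the $m$ affinoids on which $|u_i|$ is maximal. The \v Cech complex of $\mathcal I$ is the completion of $\bigotimes_{i=1}^m(\m_K\to K)$ with its first term removed. It splits according to monomials, as for projective space. Its $H^0$ is topologically spanned by the monomials with all exponents positive, and $\varphi-1$ is bijective there. The remaining cohomology is $R^{\otimes m}$ in degree $m-1$, spanned by the monomials with all exponents $\le0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
Since $p>e$, we may replace $P$ by the cover $P'$ which orders the zeros of $s_1$, and the zeros of $s_2$ as a section of $\cO(e)(-\infty)$. Put
$$H=\{z\in(F^\times)^m: z_1\cdots z_e=z_{e+1}\cdots z_m\},\qquad H'=\{z\in H:z_m=1\}.$$
Writing $s_1=t_1\cdots t_e$ and $s_2=t_{e+1}\cdots t_m$ identifies $P'$ with the pull-back of $\B^m/H'$ along $\Spa C\to\B$ in the last factor. It identifies $[P'/W]$ with $[\B^m/H]$. The coefficient system is given by the character $\xi=\prod\xi_i(z_i)$, where $\xi_i=1$ for $i\le e$, $\xi_i=\chi$ for $e<i<m$, and $\xi_m=\chi\nu$.

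The group $H'$ is a compact group times $\Z^{m-2}$. By Lemmas \ref{torsor}(1) and \ref{cech}, our complex is
\begin{equation}\label{cx}
\RG\big(H\times\varphi^\Z,\ R^{\otimes m}\otimes_{\F_p}\xi^{-1}\big)[-1].
\end{equation}
We have $H\times\varphi^\Z=(H\cap U^m)\times\Z^m$. One generator $\gamma$ of $\Z^m$ can be taken to be $\varphi^{\log_pq}(\varpi,\dots,\varpi)^{\pm1}$, which acts as a scalar from $k$ times the $q$-Frobenius of the coefficients $\Fb$. Then $\gamma-1$ is surjective on the invariants of $H\cap U^m$. So \eqref{cx} lies in degrees $\le m$ provided that $H\cap U^m$ has no higher cohomology.

To prove this, fix an embedding $k\to\Fb$. Let $\epsilon_i=1$ for $i\le e$ and $\epsilon_i=-1$ otherwise. Let $H_r$ be the kernel of the map $U^r\to U$, $z\mapsto\prod z_i^{\epsilon_i}$, and put
$$M_r=\RG\Big(H_r,\bigotimes_{i\le r}R\otimes\xi_i^{-1}\Big),$$
a complex of representations of $U^r/H_r=U$. We show by induction that $M_r$ is in degree $0$. This is clear for $r=1$. Next, $M_{r+1}=\RG(U,R\otimes\xi_{r+1}^{-1}\otimes M_r)$, where $z$ acts on $M_r$ through $z^{-\epsilon_{r+1}}$. If $M_{r+1}$ has higher cohomology, then by Lemma \ref{sen} the module $M_r$ has a quotient character $\theta$ such that
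\begin{equation}\label{special}
\xi_i\theta^{\epsilon_i}=\omega\quad\text{on }U
\end{equation}
holds for $i=r+1$. Since $U$ has dimension $d$ and no $p$-torsion, $H^d(U,M_r\otimes\theta^{-1})\ne0$. But
$$\RG(U,M_r\otimes\theta^{-1})=\bigotimes_{i\le r}\RG\big(U,R\otimes(\xi_i\theta^{\epsilon_i})^{-1}\big).$$
By Lemma \ref{sen} again, \eqref{special} holds for at least $d$ indices $i\le r$, hence for $d+1$ indices in all. As $e\le d$, it holds for some $i\le e$ and for some $i>e$. So $\theta=\omega$, and $\chi$ or $\chi\nu$ equals $\omega^2$ on $U$. Both are excluded.
\end{proof}

\section{Duality, and the adjoint of Scholze's functor}

We now pass from maps into $\cS^1\pi$ to maps into $\pi$. A different relation between $\cS$ and the Drinfeld tower appears in \cite{CDN}.

\begin{thm}\label{adjoint}
Let $2\le m\le2d$ be even, and let $\mu$ be a ramified character of $W$. For admissible $\pi$ with $\cS^0\pi=0$ we have, functorially in $\pi$,
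$$\Hom_{D^\times\times W}(\Pi_{m-1}\otimes\mu,\cS^1\pi)\cong\begin{cases}\Hom_G(\Pi_m,\pi)&\text{if }\mu=\lambda,\\0&\text{otherwise.}\end{cases}$$
\end{thm}

Let $\mathbb D$ be the derived smooth dual, i.e., the internal Hom into $k$. It is an involution on bounded complexes with admissible cohomology. For these, the duality theorem of Hansen and Mann \cite[Theorem 1.2]{HM} is a natural isomorphism
\begin{equation}\label{HM}
\mathbb D\circ\cS\cong(\cS\circ\mathbb D)(1)[2].
\end{equation}
It is stated for $\F_p$ and extends to $k$ by passing to $k$-module objects. It respects the action of $W$ on cohomology by transport of structure.

The space $\cM$ is also a $D^\times$-torsor over $\Omega=\PP^1\setminus\PP^1(F)$. So $\Pi_{m-1}$ defines a sheaf $\mathcal G$ on $\Omega$. Consider the complex of representations of $G$
$$\mathcal D=\RG\big(W,\RG_c(\Omega,\mathcal G)\otimes\mu\omega^2\big).$$

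\begin{lemma}\label{adj1}
For $\pi$ as in the theorem, $\Hom_{D^\times\times W}(\Pi_{m-1}\otimes\mu,\cS^1\pi)=H^0\RHom_G(\mathcal D[3],\pi)$.
\end{lemma}

\begin{proof}
Take the derived coinvariants of $\Pi_{m-1}\otimes\RG_c(\cM,k)\otimes\mathbb D\pi$ under $G$ and $D^\times$ in the two orders. These groups have the same dimension, so Lemma \ref{torsor}(2) gives
$$Q:=(\Pi_{m-1}\otimes\cS\mathbb D\pi)_{hD^\times}\otimes\mu\omega\ \cong\ (\RG_c(\Omega,\mathcal G)\otimes\mathbb D\pi)_{hG}\otimes\mu\omega.$$
By \eqref{HM} applied to $\mathbb D\pi$, we have $Q^*=\RHom_{D^\times}(\Pi_{m-1}\otimes\mu,\cS\pi)[2]$. As $\cS^0\pi=0$, the complex $Q$ lies in degrees $\le1$, and the left side of the lemma is dual to $H^1(Q)_W$.

The cohomology of $\cS\mathbb D\pi$ is admissible, so $W$ acts locally finitely on it, and hence on that of $Q$. By Tate duality, $H^1(Q)_W=H^3(W,Q\otimes\omega)$. Finally $\RG(W,Q\otimes\omega)=(\mathcal D\otimes\mathbb D\pi)_{hG}$, whose dual is $\RHom_G(\mathcal D,\pi)$.
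\end{proof}

\begin{proof}[Proof of Theorem \ref{adjoint}]
By the lemma it suffices to show that $\mathcal D$ lies in degrees $\le3$, and that $H^3(\mathcal D)$ is $\Pi_m$ if $\mu=\lambda$ and zero otherwise. Put $m=2e$ and $\nu=\mu\omega\lambda^{-1}$.

Consider $f:\widetilde Y_m\to\PP^1$, whose fibres are $Y(\cE_\ell)$ with $\cE_\ell\subset\cE_m$. The bundle $\cE_\ell$ is semistable exactly for $\ell\in\Omega$. It is the twist by $\cO(1)(-\infty)$ of the modification of $\cE_{m-2}$ which defines the torsor $\cM\to\Omega$. As in Lemma \ref{blowup} and Proposition \ref{scholze}, we get $Rf_*L_\chi|_\Omega=\mathcal G\otimes\chi\,[1-m]$. Hence there is a triangle
$$\mathcal D[1-m]\longrightarrow A\longrightarrow A',$$
where
$$A=\RG(W,\RG(\widetilde Y_m,L_\chi)\otimes\nu),\qquad A'=\Ind_B^G\RG(W,\RG(\{s_2(\infty)=0\},L_\chi)\otimes\nu).$$
By Lemma \ref{blowup}, $A$ lies in degrees $\le m+2$. Since $\lambda\nu=\mu\omega\ne\omega$, the group $H^{m+2}(A)$ is $\Pi_m$ if $\nu=\omega$, i.e., if $\mu=\lambda$, and is zero otherwise. It remains to show that $H^i(A')=0$ for $i>m+1$ and that $H^{m+1}(A)\to H^{m+1}(A')$ is onto.

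The locus $s_2(\infty)=0$ has three strata. The stratum $P$ contributes to $A'$ in degrees $\le m$ by Proposition \ref{vanish}, since $\chi\nu=\mu\omega^2$ and $\mu$ is ramified. The stratum $s_1=0$ is $\Div^{e-1}_F$, and contributes in degrees $\le e+1\le m$ by Theorem \ref{kunneth}. The stratum $s_2=0$ is $\Div^e_F$. It contributes in degrees $\le e+2$, and in degrees $\le e+1$ if $\nu\ne\omega$. This finishes the proof unless $m=2$ and $\nu=\omega$.

In that case the third stratum, taken over all $\ell\in\PP^1(F)$, is a closed subspace $Z=\PP^1(F)\times\Div^1_F$ of $\widetilde Y_2$, and
$$H^3(A')=H^3([Z/W],L_\chi(1))=\Pi_0\otimes H^1(F,\chi)\otimes H^2(W,\omega).$$
Let $Z'=\PP^1\times\PP^1(F)$ be the zero locus of $s(\infty)$ in $\widetilde Y_2$. It retracts onto $Z\cap Z'=\PP^1(F)\times\{\infty\}$, and its Gysin map takes values in $A$. So it suffices to show that the Gysin map
$$H^1([Z\cap Z'/W],L_\chi)\to H^3([Z/W],L_\chi(1))$$
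is onto. Over each point of $\PP^1(F)$ this is the Gysin map of the diagonal in $\Div^1_F\times\Div^1_F$. It sends $a\in H^1(F,\chi)$ to $\mathrm{pr}_1^*a\cup c_1=a\otimes c$, where $c\in H^2(W,\omega)$ is the Kummer class of the line $\cO(1)|_\infty$. That line is $\mathbb C_p$ with $w\in W$ acting by $\varpi^{\pm\deg w}w$. So $\pm c$ is the cup product of $\varpi$ with the unramified character of order $p$. This is the class of a division algebra, and is nonzero.
\end{proof}

\section{Representations of global origin, and a question}

We keep the assumption \eqref{gen}.

\begin{thm}\label{local}
Let $\pi$ be an admissible representation of $G$ with $\cS^0\pi=0$ which contains $\Pi_0=\Ind_B^G(\chi\otimes1)$. Suppose that $\cS^1\pi$ is a subrepresentation of finite codimension of $\rho\otimes J$, where $J$ is a representation of $D^\times$, and $\rho$ is a two dimensional representation of $W$ whose restriction to inertia has nonscalar semisimplification. Then $\rho$ is an extension of $\lambda$ by $1$, and there are subrepresentations
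$$0=\pi_{-1}\subset\pi_0\subset\dots\subset\pi_d\subset\pi\qquad\text{with}\qquad\pi_j/\pi_{j-1}\cong\Pi_{2j}.$$
\end{thm}

\begin{proof}
First let $\pi'\subset\pi$ be any successive extension of representations $\Pi_{2i}$. We claim that $\cS^0(\pi/\pi')=0$. Otherwise $\pi/\pi'$ contains a character $\eta\circ\det$, and $\cS^0(\eta\circ\det)$ embeds in $\cS^1\pi'$. By Proposition \ref{scholze}, $\eta^2=\chi$ and $\eta\in\{1,\lambda\}$. Then $\chi\in\{1,\omega^2\}$, which is excluded. As also $\cS^2\pi'=0$, the sequence
$$0\to\cS^1\pi'\to\cS^1\pi\to\cS^1(\pi/\pi')\to0$$
is exact.

In particular $\cS^1\Pi_0=\Pi_1$, with trivial action of $W$, embeds in $\rho\otimes J$. So $\rho_0=\rho^W$ is a line, and $\mu=\rho/\rho_0$ is ramified. We construct inductively the $\pi_j$, together with $0=J_{-1}\subset J_0\subset\dots\subset J$, such that
$$J_j/J_{j-1}\cong\Pi_{2j+1},\qquad\cS^1\pi_j=\rho\otimes J_{j-1}+\rho_0\otimes J_j.$$
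The case $j=0$ has just been done.

Suppose that $\pi_j$ and $J_j$ are constructed, with $j<d$. By \eqref{noquot}, $\rho\otimes J_j\subset\cS^1\pi$. So we get an injection
$$\alpha:\Pi_{2j+1}\otimes\mu=(\rho\otimes J_j)/\cS^1\pi_j\hookrightarrow\cS^1(\pi/\pi_j).$$
By Theorem \ref{adjoint}, $\mu=\lambda$ and $\alpha$ corresponds to a map $\phi:\Pi_{2j+2}\to\pi/\pi_j$. By functoriality $\alpha=\cS^1\phi\circ\beta$, where $\beta:\Pi_{2j+1}\otimes\lambda\to\cS^1\Pi_{2j+2}$ corresponds to the identity of $\Pi_{2j+2}$.

The map $\beta$ is injective because $\alpha$ is. It lands in the summand $\Pi_{2j+1}\otimes\lambda$, so by admissibility it is an isomorphism onto that summand. Lemma \ref{inj} now shows that $\phi$ is injective.

Let $\pi_{j+1}\subset\pi$ be the preimage of the image of $\phi$. Then $\cS^1\pi_{j+1}$ contains $\rho\otimes J_j$, and the quotient is $\Pi_{2j+3}$ with trivial action of $W$. As a subspace of $\rho\otimes J/J_j$, this quotient is $\rho_0\otimes J_{j+1}/J_j$ for a unique $J_{j+1}$. This completes the induction.
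\end{proof}

Let $\mathbf F$ be a totally real field with a place $v$ such that $\mathbf F_v=F$. Let $\mathbf B$ be a totally definite quaternion algebra over $\mathbf F$, split at $v$. Let $\bar r:\Gamma_{\mathbf F}\to\GL_2(k)$ be absolutely irreducible, with maximal ideal $\m$ in the Hecke algebra. For a level $U^v$ away from $v$ put
$$\pi^0=C^\infty\big(\mathbf B^\times\backslash(\mathbf B\otimes_{\mathbf F}\mathbb A_{\mathbf F,f})^\times/U^v,k\big)[\m].$$
By a \emph{Hecke eigenspace} for $\bar r$ we mean the kernel of a map $(\pi^0)^a\to(\pi^0)^b$ given by Hecke operators away from $v$. This includes $\pi^0$, and allows one to impose types and eigenvalues at the other places.

\begin{thm}\label{global}
Let $\pi$ be a Hecke eigenspace for $\bar r$, and assume that the restriction of $\bar r$ to inertia at $v$ has nonscalar semisimplification. Suppose that $\pi$ contains $\Ind_B^G(\chi\eta\otimes\eta)$, with $\chi$ and $p$ as in \eqref{gen}. Then $\pi\otimes(\eta\circ\det)^{-1}$ contains a successive extension of $\Pi_0(\chi),\Pi_2(\chi),\dots,\Pi_{2d}(\chi)$.
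\end{thm}

\begin{proof}
The representation $\pi^0$ is admissible with a central character, and $\cS^0\pi^0=0$ since $\bar r$ is absolutely irreducible. By \cite[\S5, Theorem 6.2, Proposition 7.7]{S1}, $\cS^1\pi^0$ embeds Hecke-equivariantly in the $\m$-torsion of the cohomology of a tower of Shimura curves, which has the form $\bar r\otimes J^0$. The norm one subgroup of $D^\times$ acts trivially on the cokernel, which is therefore finite dimensional.

The Hecke operators commute with $\Gamma_{\mathbf F}$, so they act through $J^0$. Let $J$ be the kernel of $(J^0)^a\to(J^0)^b$. The functor $\cS^0$ vanishes on subrepresentations of $(\pi^0)^b$ and is finite dimensional on its quotients. Hence $\cS^1\pi$ embeds in $\bar r\otimes J$ with finite codimension. Twisting $\pi$, or changing the normalization of the actions on $\cM$, only twists $\bar r|_W$ and $J$ by characters. So Theorem \ref{local} applies.
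\end{proof}

Suppose now that $F$ is unramified, that $\bar r|_{\Gamma_F}$ is reducible, and that $\pi$ is a Hecke eigenspace satisfying the genericity and multiplicity one hypotheses of \cite{BHHMS}. It is proved there that $\pi$ contains a principal series and has length at most $d+1$, and that all but two of its constituents are supersingular. Their genericity condition implies \eqref{gen}. Twist $\pi$ so that it contains $\Pi_0(\chi)$.

\begin{cor}\label{exact}
The Jordan--H\"older constituents of $\pi$ are exactly
$$\Pi_{2j}(\chi)=H^{2j}\big((\BC(\cO(j)^2)\setminus0)/F^\times,\ L_\chi\big),\qquad0\le j\le d.$$
Moreover, for a character $\theta$ of a maximal torus $E^\times$ extending $\chi$:
\begin{enumerate}
\item If $E$ is a field, $\Ext^a_{E^\times}(\theta,\pi)$ vanishes for $a\ne0$. For $a=0$ it has dimension $2^{2d-1}$, and has a filtration with quotients $\bigwedge^{2j}H^1(E,\theta)$.
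\item If $E=F\times F$ and $\theta_1,\theta_2\ne1,\omega$, it vanishes for $a\ne1$. For $a=1$ it has dimension $\binom{2d}d$, and has a filtration with quotients $\bigwedge^jH^1(F,\theta_1)\otimes\bigwedge^jH^1(F,\theta_2)$.
\end{enumerate}
\end{cor}

\begin{proof}
The $d+1$ subquotients given by Theorem \ref{global} are nonzero by Theorem \ref{branch}(1). The bound on the length forces them to be irreducible and to exhaust $\pi$. Now apply Theorem \ref{branch}(2).
\end{proof}

In case (1), Tate duality makes $H^1(E,\rho\otimes\omega_E\theta^{-1})$ a quadratic space of dimension $4d$, with a maximal isotropic subspace dual to $H^1(E,\theta)$. So the graded space $\bigoplus_j\bigwedge^{2j}H^1(E,\theta)$ is one of its half-spin spaces. Spinors of Galois cohomology are also what relative Langlands duality \cite{BZSV} attaches to periods, which suggests the following.

\begin{question}
For arbitrary $\rho$, including irreducible ones, are the spaces of $E^\times$-eigenvectors in the representations of $\GL_2(F)$ and $D^\times$ attached to $\rho$ naturally the two half-spin spaces of $H^1(E,\rho\otimes\omega_E\theta^{-1})$? This would be the mod $p$ form of the Tunnell--Saito dichotomy.
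\end{question}

\end{document}
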